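\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\ZZ}{\mathbb{Z}}

\title{Marshall Hall's Theorem and\\ universal traversal sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that an element of length $L$ in a non-abelian free group lies in a proper free factor of a subgroup of index at most $L^{1/3+o(1)}$. The exponent is optimal, and the action on cosets can be taken to be alternating. The same construction shows that universal traversal sequences for $d$-regular graphs on $n$ vertices have length $\Omega(dn^3)$ for $3\leq d\leq n/3-2$. This matches the classical upper bound up to a factor of $\log n$.
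\end{abstract}

\begin{definition}[Gupta--Kapovich \cite{GK}]
Let $F$ be a free group of finite rank $r\geq 2$, with a fixed basis. The \emph{simplicity index} of $\gamma\in F$ is the least index of a subgroup $K\subseteq F$ such that $\gamma$ lies in a proper free factor of $K$.
\end{definition}

This number is finite by Marshall Hall's Theorem \cite{Hall}. In Stallings's proof \cite{Stallings}, one draws $\gamma$ in a finite graph that immerses in the rose, and then adds edges until the immersion becomes a covering. Wilton showed that, as long as at least one edge is missing, the covering can be chosen to have alternating monodromy \cite{Wilton}; Buran proved the corresponding separability theorem for surface groups \cite{Buran}. Such a cover has at least as many sheets as the immersed graph has vertices. So the basic quantitative question is how small a graph can be if it carries $\gamma$ and still has an edge missing.

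A circle labelled by $\gamma$ gives a bound that is linear in the length $L$ of $\gamma$. Gupta and Kapovich proved a lower bound of order $\log L/\log\log L$ for the worst case, and asked for the true asymptotics \cite{GK}. We find the exponent. Here $\log^*L$ is the number of times that $\log_2$ must be applied to $L$ to reach a number at most $1$.

\begin{letterthm}\label{t: Free}
There is an absolute constant $C$ such that every $\gamma\in F$ of length $L\geq 1$ lies in a proper free factor of a subgroup $K$ with
\[
|F:K|\leq C\,3^{\log^*L}\,L^{1/3}~,
\]
where $F$ acts on $F/K$ as the full alternating group. Conversely, there is $c=c(r)>0$ such that, for every large $L$, some element of length at most $L$, not a proper power, has simplicity index at least $c(L/\log L)^{1/3}$.
\end{letterthm}

An older form of the same question, due to Cook, arose in the study of graph connectivity in logarithmic space \cite{AKLLR}.

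\begin{definition}
A \emph{labelling} of a $d$-regular graph numbers the edges at each vertex from $1$ to $d$. The two ends of an edge may receive different numbers. A word in $\{1,\ldots,d\}$ and an initial vertex then determine a walk. The word is a \emph{universal traversal sequence} for $(d,n)$ if this walk visits every vertex, for every connected, simple, $d$-regular graph on $n$ vertices, every labelling and every initial vertex. For $dn$ even, $U(d,n)$ is the least length of such a word.
\end{definition}

Aleliunas, Karp, Lipton, Lov\'asz and Rackoff proved that a random word of polynomial length is universal \cite{AKLLR}. Kahn, Linial, Nisan and Saks sharpened their bound to $U(d,n)=O(dn^3\log n)$ \cite{KLNS}. In the other direction, Borodin, Ruzzo and Tompa proved that
\begin{equation}\label{e: BRT}
U(d,n)=\Omega\big(d^2n^2+dn^2\log(n/d)\big)\qquad\text{for }3\leq d\leq n/3-2
\end{equation}
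\cite{BRT}. This is nearly optimal when $d$ is proportional to $n$. For fixed $d\geq 3$, the exponent of $n$ was raised to $2.29$ by Tompa \cite{Tompa}, to $2.43$ by Buss and Tompa \cite{BT} and to $2.51$ by Dai and Flannery \cite{DF}; the last is the best earlier bound that we know. Our main theorem shows that the exponent is $3$.

\begin{letterthm}\label{t: Traversal}
Let $d\geq 3$ and $n\geq 30d$, with $dn$ even. Then
\[
U(d,n)>\frac{dn^3}{2\cdot 10^6}~.
\]
\end{letterthm}

Together with (\ref{e: BRT}), this gives $U(d,n)=\Omega(dn^3)$ throughout the range $3\leq d\leq n/3-2$. Thus no sequence in this range improves on a random one by more than a factor of $O(\log n)$.

\begin{remark}
In the graphs that we construct, every edge that the walk meets has the same label at both ends. A walker therefore learns nothing by looking at the label through which it arrives. It follows that the bound of Theorem \ref{t: Traversal} holds for Kouck\'y's universal exploration sequences \cite{Koucky}. Indeed, it holds for any deterministic walker that sees only labels and cannot mark the graph, whatever its memory.
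\end{remark}

There is also a consequence for surfaces. Patel proved that a closed geodesic of length $\ell$ lifts to a simple one in a cover of degree $O(\ell)$ \cite{Patel}, and Gaster showed that this is sharp \cite{Gaster}. Gupta and Kapovich asked about the degree needed for a lift that merely fails to fill \cite{GK}. It is much smaller.

\begin{letterthm}\label{t: Surface}
Let $\Sigma$ be a closed, orientable, hyperbolic surface. Every closed geodesic of length $\ell$ has a closed lift, to a connected cover of degree at most $\ell^{1/3+o(1)}$, that is disjoint from some simple closed geodesic.
\end{letterthm}

The proofs end with an argument of Borodin, Ruzzo and Tompa \cite{BRT}: if a walk visits part of a graph on few occasions, then linear algebra provides a connected double cover in which one copy of that part is never visited. The plan of combining this with a long chain that is rarely crossed is also theirs, and the papers \cite{Tompa,BT,DF} study recursively labelled paths for the purpose. The new ingredient is the way in which the chain is built. We join two copies of a chain by taking a random double cover of a small graph at one end. Whatever the word, a walk that reaches the junction from one end comes out at the other with probability at most about one half. Doubling the length of the chain therefore divides the number of crossings by about four, just as it would for a random walk.

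We do not remove the remaining logarithmic gap, and the method says nothing about cycles ($d=2$). Nor does it make $\gamma$ primitive, because it produces an edge that is never traversed, and not one that is traversed exactly once.

\begin{conjecture}
Every $\gamma\in F\smallsetminus 1$ of length $L$ that is not a proper power belongs to a basis of a subgroup of index at most $L^{1/3+o(1)}$.
\end{conjecture}

By Bou-Rabee's appendix to \cite{GK}, this would imply that every law of $S_n$ has length at least $n^{3-o(1)}$. See \cite{BMM} for a recent discussion of that problem.

Section \ref{s: Covers} contains the two facts about double covers that we need. Theorem \ref{t: Traversal} is proved in Section \ref{s: Traversal}. In Section \ref{s: Factors} we adapt the construction to closed paths, and obtain Theorem \ref{t: Surface} and the upper bound in Theorem \ref{t: Free}. The lower bound, which is a standard counting argument, occupies Section \ref{s: Lower}.

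\section{Paths and double covers}\label{s: Covers}

All graphs are finite. Loops and multiple edges are allowed unless the graph is called simple. Paths are edge paths, and they may backtrack. If $A$ is a set of edges of $Y$, then $Y-A$ is obtained by deleting these edges and keeping all the vertices.

\begin{definition}
A set $A$ of edges of a connected graph $Y$ is \emph{non-separating} if $Y-A$ is connected.
\end{definition}

The maximal non-separating sets are the complements of the maximal trees. Their common size, $\#E(Y)-\#V(Y)+1$, is the \emph{rank} of $Y$.

Let $A$ be non-separating and let $x\in\FF^A$. Set $x_e=0$ for $e\notin A$. The double cover $Y_x$ has vertex set $V(Y)\times\FF$, and an edge $e$ from $u$ to $v$ lifts to edges from $(u,i)$ to $(v,i+x_e)$. We call $i$ the \emph{sheet} of the vertex $(u,i)$. An edge $e\notin A$ has one lift $e\times\{i\}$ in each sheet. Labels and orientations pull back to $Y_x$, and $Y_x$ is simple if $Y$ is.

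For a path $P$ in $Y$, let $x(P)$ be the sum of $x_e$ over the edges of $P$, counted with multiplicity. This is a linear function of $x$.

\begin{remark}\label{r: Connected}
The lift of $P$ that starts in sheet $i$ ends in sheet $i+x(P)$. If $x\neq 0$ then $Y_x$ is connected, because it contains two copies of $Y-A$ and an edge that joins them.
\end{remark}

The first part of the next lemma is the observation of Borodin, Ruzzo and Tompa.

\begin{lemma}\label{l: Choice}
Let $W\subseteq\FF^A$ be a subspace of dimension at least $\rho\geq 1$, and let $P_1,\ldots,P_t$ be paths in $Y$, not necessarily distinct.
\begin{enumerate}
\item If $t<\rho$, there is a non-zero $x\in W$ with $x(P_j)=0$ for all $j$.
\item For any $t$, there is a non-zero $x\in W$ with
\[
\#\{j\mid x(P_j)=1\}\leq\frac{t}{2(1-2^{-\rho})}~.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case we have a homogeneous linear system with fewer equations than unknowns. For the second, choose $x$ uniformly from $W\smallsetminus 0$. A linear function takes the value $1$ on at most half of $W$. So $x(P_j)=1$ with probability at most
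\[
\frac{\#W/2}{\#W-1}\leq\frac{1}{2(1-2^{-\rho})}~.
\]
Summing over $j$ bounds the expected number of such indices, and some $x$ does at least as well as the average.
\end{proof}

\section{Universal traversal sequences}\label{s: Traversal}

Fix $d\geq 3$ and a word $w=w_1\cdots w_L$ in $\{1,\ldots,d\}$. After renaming the letters, we may assume that $1$ occurs at most $L/d$ times.

\begin{definition}
A \emph{coloured graph} is a connected simple graph whose edges are coloured $1,\ldots,d$, with exactly one edge of each colour at each vertex.
\end{definition}

We label both ends of an edge by its colour. Each letter then permutes the vertices. Hence a path is determined by its label together with either its initial or its terminal vertex, and two walks that read $w$ from different vertices are never at the same vertex at the same time. Every edge lies on a circle of two alternating colours, so no single edge separates.

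For $k\geq d$, let $C_k$ be the coloured graph with vertex set $\ZZ/k\times\{0,1\}$ in which colour $j$ joins $(z,0)$ to $(z+j,1)$. It has $2k$ vertices and rank $(d-2)k+1$. So, for any edge $g$, the graph $C_k-\{g\}$ has a non-separating set of $(d-2)k$ edges.

Suppose that $uv$ and $u'v'$ are edges of colour $1$ in disjoint coloured graphs. The \emph{sum} along these edges is formed by replacing them with edges $uu'$ and $vv'$ of colour $1$. It is again a coloured graph. If one summand is $C_k$, attached along $g$, then a non-separating set in $C_k-\{g\}$ is non-separating in the sum.

\begin{definition}
A \emph{chain} is a coloured graph $R$ with two distinct edges $e,f$ of colour $1$, called its \emph{ends}. A \emph{crossing from $e$ to $f$} consists of times $s<t$ with $w_s=w_t=1$, together with a path in $R-\{e,f\}$, labelled $w_{s+1}\cdots w_{t-1}$, from an endpoint of $e$ to an endpoint of $f$. Crossings from $f$ to $e$ are defined likewise. The total number of crossings in the two directions is denoted by $c(R)$.
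\end{definition}

The definition involves only $R-\{e,f\}$. So $c(R)$ counts the passages through $R$ made by all the walks that read $w$, whatever graphs are summed with $R$ along its ends.

A crossing is determined by $s$ and its initial vertex, because $t$ is the next time at which the letter $1$ is read at an endpoint of $e$ or $f$. Therefore every chain satisfies
\begin{equation}\label{e: Trivial}
c(R)\leq 4L/d~.
\end{equation}

The next lemma is the key step.

\begin{lemma}\label{l: Chain doubling}
For any chain $R$ and any $k\geq d$, there is a chain $R'$ with $2(\#V(R)+2k)$ vertices such that
\[
c(R')\leq\frac{c(R)}{2(1-2^{-(d-2)k})}~.
\]
\end{lemma}
\begin{proof}
Let $Y$ be the sum of $R$ and $C_k$ along the end $f$ and an edge $g$. Let $A$ be a non-separating set of $\rho=(d-2)k$ edges in $C_k-\{g\}$.

An \emph{excursion} consists of times $s<t$ with $w_s=w_t=1$, together with a path in $Y-\{e\}$, labelled $w_{s+1}\cdots w_{t-1}$, that starts and finishes at endpoints of $e$ and visits $C_k$. The part of an excursion before it first leaves $R$ is a crossing from $e$ to $f$. The part after it last returns to $R$ is a crossing from $f$ to $e$. Either of these crossings determines the excursion, since we can read $w$ forwards from the first or backwards from the second. So there are at most $c(R)/2$ excursions.

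By part 2 of Lemma \ref{l: Choice}, there is a non-zero $x\in\FF^A$ that takes the value $1$ on at most
\[
\frac{c(R)}{4(1-2^{-\rho})}
\]
excursions. Let $R'=Y_x$, with ends $e\times\{0\}$ and $e\times\{1\}$. It is a chain by Remark \ref{r: Connected}.

A crossing of $R'$ projects to a path $P$ in $Y-\{e\}$ between endpoints of $e$, with $x(P)=1$. Such a path traverses an edge of $A$, and so it is an excursion. Each excursion has two lifts, and the bound follows.
\end{proof}

\begin{lemma}\label{l: Long chain}
For every power of two $m\geq 1$, there is a chain $R$ with at most $10dm$ vertices and with $c(R)\leq 5L/(dm)$.
\end{lemma}
\begin{proof}
Let $R_0=C_d$, with any two edges of colour $1$ as its ends. Obtain $R_i$ from $R_{i-1}$ by applying Lemma \ref{l: Chain doubling} with $k=di$. Then
\[
2^{-i}\,\#V(R_i)=2d+\sum_{j=1}^i\frac{4dj}{2^j}\leq 10d~.
\]
Since $(d-2)dj\geq 3j$, we also have, by (\ref{e: Trivial}),
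\[
2^i\,c(R_i)\leq\frac{4L}{d}\prod_{j\geq 1}(1-8^{-j})^{-1}\leq\frac{4L}{d}\cdot\frac{7}{6}\leq\frac{5L}{d}~.
\]
Take $R=R_i$, where $2^i=m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: Traversal}]
Suppose that $L\leq dn^3/(2\cdot 10^6)$. Let $m$ be the power of two with $30dm\leq n<60dm$. Then
\begin{equation}\label{e: Length}
L<\frac{60^3}{2\cdot 10^6}\,d^4m^3<\frac{2}{15}\,d^4m^3~.
\end{equation}

Take the chain $R$ of Lemma \ref{l: Long chain}. Form $Y$ by summing it with a copy $S$ of $C_{dm}$ along $e$, and with a copy $T$ of $C_d$ along $f$. Then $Y$ has at most $14dm$ vertices, and it has a non-separating set $A$ of $(d-2)dm$ edges, all of which lie in $S$.

Consider the $2dm$ walks that read $w$ from the vertices of $S$. No crossing of $R$ belongs to two of them. So one of these walks, $P$, contains $t$ crossings from $e$ to $f$, where, by (\ref{e: Length}),
\[
t\leq\frac{c(R)}{2dm}\leq\frac{5L}{2d^2m^2}<\frac{d^2m}{3}\leq\#A~.
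\]
Let $P_1,\ldots,P_t$ be the initial segments of $P$ that finish with these crossings. By part 1 of Lemma \ref{l: Choice}, there is a non-zero $x\in\FF^A$ with $x(P_j)=0$ for all $j$. The cover $Y_x$ is a coloured graph with at most $28dm$ vertices.

Lift $P$ to $Y_x$, starting in sheet $0$. Suppose that $P$ is in $T$ at some time. Since it was last in $S$, it has made a crossing from $e$ to $f$, and it has traversed no edge of $A$. The lift was in sheet $0$ at the end of that crossing, and so it is still in sheet $0$. Therefore the lift never visits the copy of $T$ in sheet $1$.

It remains to bring the number of vertices up to $n$. Let $k=n-\#V(Y_x)$, so that $k\geq 2d$. If $n$ is even then so is $k$, and we sum $Y_x$ with $C_{k/2}$ along an edge of colour $1$ in the unvisited copy of $T$. If $n$ is odd then $d$ is even. In that case we use instead the graph on $\ZZ/k$ that joins $z$ to $z\pm 1,\ldots,z\pm d/2$, labelled arbitrarily, and let the two new edges inherit the labels at their endpoints. In both cases the result is a connected, simple, labelled, $d$-regular graph on $n$ vertices. The lifted walk is unchanged, and so $w$ is not universal.
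\end{proof}

\section{Free factors}\label{s: Factors}

Let $X$ be the rose whose petals are labelled by the basis $\alpha_1,\ldots,\alpha_r$ of $F$. Subgroups of index $n$ correspond to connected, based, $n$-sheeted covers $Y\to X$. Such a cover has rank $(r-1)n+1>n$. Each of its edges lies on a circle labelled by a power of a generator, so no single edge separates.

\begin{remark}\label{r: Missing edge}
Suppose that a loop representing $\gamma\in F$ has a closed lift to $Y$ that misses an edge $e$, and base $Y$ at the start of the lift. Then $\gamma$ lies in $\pi_1(Y-\{e\})$, which is a proper free factor of $\pi_1(Y)$.
\end{remark}

\begin{proposition}\label{p: Missing edge}
Let $\gamma$ be a closed path of length $L\geq 1$ in $X$. There is a connected cover of $X$ with at most $204\cdot 3^{\log^*L}L^{1/3}$ sheets in which some closed lift of $\gamma$ misses an edge.
\end{proposition}

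The sums used in Section \ref{s: Traversal} need not keep a path closed, so here we use double covers only. We must then enlarge the ends of the chain by a separate operation, and this is the source of the factor $3^{\log^*L}$.

Let $A$ and $B$ be disjoint sets of edges in a graph. Follow a closed path, writing the letter $A$ or $B$ whenever it traverses an edge of the corresponding set. This produces a cyclic word, in which $AB$ and $BA$ occur equally often. Their common number of occurrences is the \emph{alternation number} of the path.

If the path traverses $B$ at all, then these traversals cut it into segments. We call a segment an \emph{excursion} if it traverses an edge of $A$. The number of excursions is the alternation number.

\begin{definition}
An \emph{$(n,\rho,a)$-cover} consists of a connected $n$-sheeted cover $Y$ of $X$, a closed lift $\gamma_Y$ of $\gamma$, and disjoint sets $A,B$ of $\rho$ edges each, such that $A\cup B$ is non-separating and the alternation number of $\gamma_Y$ is at most $a$.
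\end{definition}

\begin{lemma}\label{l: Doubling}
If there is an $(n,\rho,a)$-cover with $\rho\geq 2$, then there is a $(2n,\rho,a')$-cover with
\[
a'=\frac{a}{4(1-2^{1-\rho})}~.
\]
\end{lemma}
\begin{proof}
The space $W=\{x\in\FF^A\mid x(\gamma_Y)=0\}$ has dimension at least $\rho-1$. By part 2 of Lemma \ref{l: Choice}, some non-zero $x\in W$ takes the value $1$ on at most $2a'$ excursions. (If $\gamma_Y$ misses $B$, take any non-zero $x\in W$.) The path $\gamma_Y$ has a closed lift to $Y_x$.

As the new sets of edges, take $B\times\{0\}$ and $B\times\{1\}$. Deleting both from $Y_x$ leaves $(Y-B)_x$, which is connected by Remark \ref{r: Connected}. Two consecutive traversals of $B$ lift to different sheets exactly when the segment between them is an excursion on which $x$ takes the value $1$. So the new cyclic word changes letter at most $2a'$ times, and the new alternation number is at most $a'$.
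\end{proof}

\begin{lemma}\label{l: Widening}
If there is an $(n,\rho,a)$-cover with $n$ even and $2\leq\rho\leq n/4$, then there is a $(4n,n/2,a/2)$-cover.
\end{lemma}
\begin{proof}
The rank of $Y$ exceeds $2\rho+n/2$. So there is a set $D$ of $n/2$ edges, disjoint from $A\cup B$, such that $A\cup B\cup D$ is non-separating.

Choose a non-zero $x\in\FF^A$ with $x(\gamma_Y)=0$, and let $\gamma'$ be a closed lift of $\gamma_Y$ to $Y'=Y_x$. By Remark \ref{r: Connected}, the set of all lifts of $B\cup D$ is non-separating in $Y'$. Next choose a non-zero $x'\in\FF^{B\times\{1\}}$ with $x'(\gamma')=0$, and let $\gamma''$ be a closed lift of $\gamma'$ to $Y''=Y'_{x'}$. By Remark \ref{r: Connected} again, the set of all lifts of $D$ is non-separating in $Y''$. Let $A''$ and $B''$ be the two lifts of $D\times\{0\}$ to $Y''$.

Consider a segment of $\gamma''$ between consecutive traversals of $A''\cup B''$, one in $A''$ and the other in $B''$. Its image in $Y'$ starts in sheet $0$. Since $x'$ takes the value $1$ on this image, it traverses an edge of $B\times\{1\}$. To reach sheet $1$ it must first traverse a lift of an edge of $A$. So the corresponding segment of $\gamma_Y$ contains an occurrence of $AB$ in the cyclic word of $\gamma_Y$.

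These segments are disjoint, and hence there are at most $a$ of them. Their number is twice the alternation number of $\gamma''$.
\end{proof}

\begin{lemma}\label{l: Finish}
If there is an $(n,\rho,a)$-cover with $a<\rho$, then some closed lift of $\gamma$ misses an edge in a connected cover with at most $2n$ sheets.
\end{lemma}
\begin{proof}
We may assume that $\gamma_Y$ traverses $B$. By part 1 of Lemma \ref{l: Choice}, some non-zero $x\in\FF^A$ vanishes on every excursion. Every traversal of $A$ lies in an excursion, so $x(\gamma_Y)=0$. A lift of $\gamma_Y$ to $Y_x$ is therefore closed, and all its traversals of lifts of $B$ lie in the same sheet. It misses the copy of $B$ in the other sheet.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p: Missing edge}]
A closed path in a connected graph of rank at least two has a closed lift to some connected double cover, by part 1 of Lemma \ref{l: Choice}. Applying this four times gives a $16$-sheeted cover, of rank at least $17$. Any choice of $A$ and $B$, with four edges each and with non-separating union, makes it a $(16,4,L)$-cover.

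We now proceed in rounds. A round that begins with an $(n,\rho,a)$-cover consists of $\rho$ applications of Lemma \ref{l: Doubling}, followed by one application of Lemma \ref{l: Widening}. Throughout, $n$ is a power of two, $4\leq\rho\leq n/4$ and $a\leq L$. Each round replaces $\rho$ by $2^{\rho}n/2\geq 2^\rho$.

Consider the quantity $an^2$, which is initially $16^2L$. For $\rho\geq 4$ we have
\[
(1-2^{1-\rho})^\rho\geq 1-\rho\,2^{1-\rho}\geq 1/2~.
\]
So the applications of Lemma \ref{l: Doubling} in one round together multiply $an^2$ by at most $2$. Lemma \ref{l: Widening} multiplies it by $8$.

Stop as soon as $a<n$, even in the middle of a round. Let $h=\log^*L$. After $h$ complete rounds we would have $n>\rho\geq L\geq a$, so we stop by then. Therefore
\[
an^2\leq N^3~,\qquad\text{where}\quad N=(16^{h+2}L)^{1/3}>4~,
\]
at every stage. As long as $a\geq n$, this forces $n\leq N$. No step multiplies $n$ by more than $4$, so $n\leq 4N$ when we stop.

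One more application of Lemma \ref{l: Widening} gives a $(4n,n/2,a/2)$-cover, and Lemma \ref{l: Finish} applies to it. The resulting cover has at most
\[
8n\leq 32N\leq 204\cdot 3^hL^{1/3}
\]
sheets.
\end{proof}

The missing edge lets us make the action alternating. We follow the construction of \cite{Wilton}, but in place of Jordan's theorem we use two classical results that keep the degree linear (see \cite[\S\S 3.5 and 5.4]{DM}).

\begin{theorem}[Burnside, Bochert]\label{t: Classical}
A transitive group of prime degree $p$ is either $2$-transitive or conjugate into $\mathrm{AGL}_1(p)$. There is an absolute constant $0<\epsilon\leq 1/2$ such that any $2$-transitive group of degree $p$, in which some non-trivial element moves fewer than $\epsilon p$ points, contains $A_p$.
\end{theorem}

\begin{lemma}\label{l: Alternating}
Let $e$ be an edge of a connected $n$-sheeted cover $Y$ of $X$. Then $Y-\{e\}$ is a proper subgraph of a connected cover with $O(n)$ sheets, on whose vertices $F$ acts as the alternating group. The implied constant is absolute.
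\end{lemma}
\begin{proof}
We may assume that $e$ is labelled $\alpha_1$. Choose a prime $p$ with
\[
(n+3)/\epsilon<p\leq 2(n+3)/\epsilon~,
\]
and add new vertices $z_1,\ldots,z_k$, where $k=p-n\geq 3$.

Subdivide $e$ using either $z_1,\ldots,z_k$ or $z_2,\ldots,z_k$, and in the latter case let $\alpha_1$ fix $z_1$. On the new vertices, let $\alpha_2$ act as either $(z_1\,z_2)$ or $(z_1\,z_2\,z_3)$. For $i>2$, let $\alpha_i$ act on them as either the identity or $(z_1\,z_2)$. In each case the two options have opposite signs, and we choose the one that makes the generator even.

The resulting action is transitive. The element $\alpha_2$ acts non-trivially and moves at most $n+3<\epsilon p$ points. In particular it fixes at least two points, which no non-trivial element of $\mathrm{AGL}_1(p)$ does. By Theorem \ref{t: Classical}, the image of $F$ is $A_p$.
\end{proof}

Proposition \ref{p: Missing edge}, Lemma \ref{l: Alternating} and Remark \ref{r: Missing edge} together prove the upper bound in Theorem \ref{t: Free}.

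\begin{proof}[Proof of Theorem \ref{t: Surface}]
Fix disjoint simple closed geodesics $c_1,c_2$ in $\Sigma$ whose union does not separate, and choose a transverse orientation for each. Cutting along them gives a connected surface $\Sigma_0$. Let $X$ be the rose with two petals. A connected cover $Y$ of $X$ determines a connected cover $\Sigma_Y$ of $\Sigma$ of the same degree: take a copy of $\Sigma_0$ for each vertex, and glue along a copy of $c_i$ for each edge labelled $\alpha_i$.

Let $\gamma$ be a closed geodesic of length $\ell$. If it does not cross $c_1\cup c_2$ then it is already disjoint from one of the two. Otherwise, its crossings spell a closed path in $X$. This path has length $O(\ell)$, because distinct lifts of $c_1$ and $c_2$ to the hyperbolic plane are a definite distance apart. Apply Proposition \ref{p: Missing edge} to it. The corresponding lift of $\gamma$ to $\Sigma_Y$ is closed, and it is disjoint from the copy of $c_1$ or $c_2$ given by the missed edge.
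\end{proof}

\section{The lower bound}\label{s: Lower}

To finish the proof of Theorem \ref{t: Free}, we combine the counting argument of \cite{AKLLR} with Whitehead's Lemma. Gupta and Kapovich also use Whitehead's Lemma for their lower bounds \cite{GK}.

The \emph{Whitehead graph} of a cyclically reduced loop at a vertex $v$ has the half-edges at $v$ as its vertices, and has an edge for each turn that the loop takes at $v$. Whitehead's Lemma says that, if a cyclically reduced loop in a rose of rank at least two is conjugate into a proper free factor, then its Whitehead graph is disconnected or has a cut vertex \cite{StallingsW}. The following extension is well known; the proof uses the splicing operation of \cite{Manning}.

\begin{lemma}\label{l: Whitehead}
Let $Y$ be a connected cover of $X$. A cyclically reduced loop that traverses every reduced path of length two in $Y$ is not conjugate into a proper free factor of $\pi_1(Y)$.
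\end{lemma}
\begin{proof}
Each Whitehead graph contains a complete graph on its vertices, so it is connected and has no cut vertex. By Whitehead's Lemma, it suffices to show that this property survives when we collapse an edge with distinct endpoints $u$ and $v$.

Let $h$ and $h'$ be the halves of that edge at $u$ and $v$, and let $W_u$ and $W_v$ be the Whitehead graphs there. The collapsed loop is still cyclically reduced. Its Whitehead graph at the new vertex consists of the connected graphs $W_u\smallsetminus h$ and $W_v\smallsetminus h'$, together with edges between them that meet every neighbour of $h$ and of $h'$. So it is connected. If we delete a vertex $z$ of $W_u\smallsetminus h$, then every component of $W_u\smallsetminus\{h,z\}$ contains a neighbour of $h$, and is therefore joined to $W_v\smallsetminus h'$. Thus $z$ is not a cut vertex. The same argument applies to the vertices of $W_v\smallsetminus h'$.
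\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t: Free}]
Implied constants may depend on $r$. Fix $n\geq 2$, and let $Y$ be a connected cover of $X$ with at most $n$ sheets. A random reduced word, read from a vertex of $Y$, defines a Markov chain on the $M\leq 2rn$ oriented edges. Each state has $q=2r-1$ equally likely successors and $q$ predecessors. So the uniform measure is stationary, and accessibility is a symmetric relation. Two oriented edges with the same terminal vertex have a common successor. Since $Y$ is connected, it follows that the chain is irreducible.

The expected return time to a state $u$ is $M$. Hence the expected time to reach $u$ from any successor of $u$ is at most $qM$. Any state can be reached from $u$ by a sequence of fewer than $M$ successors, so the expected time to reach $u$ from any state is at most $qM^2$. By Markov's inequality, whatever has happened so far, a given reduced path of length two is traversed within the next $2qM^2+1$ steps with probability at least $1/(2q)$.

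There are $e^{O(n\log n)}$ ways to choose the cover, the initial vertex and the path of length two. By the union bound, some reduced word of length $O(n^3\log n)$ traverses the chosen path in every case. Extend it to a cyclically reduced word $\gamma$ whose length is prime and is still $O(n^3\log n)$. Since $\gamma$ involves more than one generator, it is not a proper power. By Lemma \ref{l: Whitehead}, its simplicity index exceeds $n$. Taking $n$ to be a small multiple of $(L/\log L)^{1/3}$ completes the proof.
\end{proof}

\end{document}
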